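\documentclass{article}
\usepackage{amsthm,amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bB}{\mathbf{B}}

\begin{document}
\title{On the singularities of almost every mean convex flow in a Riemannian manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
We prove that in an arbitrary smooth Riemannian manifold, of any dimension, the mean curvature flow of a generic mean convex hypersurface has finitely many singular points in every bounded time interval, and that each of them is spherical or a nondegenerate cylindrical singularity. The metric is fixed, and only the initial hypersurface is perturbed. Genericity holds in the sense of Baire category and in the sense of measure. In Euclidean space the density of such flows was recently proved by Daniels-Holgate, Hershkovits and Sz\'ekelyhidi.

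\tableofcontents

\section{Introduction}

Let $N$ be a smooth Riemannian manifold of dimension $n+1\geq 3$, and let $K\subset N$ be a compact domain whose boundary is smooth and has positive mean curvature. We move the boundary by mean curvature flow (MCF),
\begin{align}
\partial_t x=-H\nu ,
\end{align}
where $\nu$ is the outward normal. The level set flow \cite{CGG,ES,Il1} continues it through singularities. The hypersurfaces are the level sets $M_t=\{u=t\}$ of the arrival time $u$, which solves
\begin{align}\label{eq:arr}
|Du|\,\mathrm{div}\frac{Du}{|Du|}=-1 .
\end{align}

By the work of White \cite{W1,W2,W3}, Haslhofer and Kleiner \cite{HK}, and Haslhofer and Hershkovits \cite{HH}, every tangent flow at a singular point is a shrinking sphere or cylinder. The singular set need not be finite: a thin torus of revolution collapses to a circle. Ilmanen \cite[Problem 9]{Il2} asked whether a generic flow has only point singularities, see also \cite{CMP}.

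In Euclidean space this is now well understood. Colding and Minicozzi \cite{CM1} proved that cylindrical tangent flows are unique. The next order of the expansion was studied in \cite{AV}, by Gang \cite{G} for $\R^3\times\mathbb S^1$, and by Sun and Xue \cite{SX} in general. Sun, Wang and Xue \cite{SWX} proved that nondegenerate singularities are isolated. Sz\'ekelyhidi \cite{Sz1,Sz2} showed that they are generic at the first singular time. Finally Daniels-Holgate, Hershkovits and Sz\'ekelyhidi \cite{DHS} proved that if a compact flow in $\R^{n+1}$ has only multiplicity one spherical and cylindrical singularities, then arbitrarily small perturbations of the initial data make all of them nondegenerate.

The ambient metric matters. Fang, Han and Wang \cite{FHW} used analyticity to prove that every mean convex flow in $\R^3$ has a singular set made of finitely many points and circles. In contrast Tsiamis \cite{T} found smooth metrics, arbitrarily close to the flat one, with noncompact mean convex flows whose singular set is any prescribed closed subset of a line. So in a general smooth manifold a genericity theorem is the natural goal.

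In this paper we prove that theorem, in every dimension and for every fixed smooth metric. We also prove that degenerate singularities have probability zero under random perturbations of the initial hypersurface. To our knowledge this global statement is new even in $\R^{n+1}$.

There are two obstacles to adapting the Euclidean theory. Translations are no longer symmetries of the flow. Moreover the normal form, the isolatedness and the backward uniqueness theorem quoted above are all Euclidean results. We use none of them, and work directly with the arrival time.

Our main tool is a maximum principle, Lemma \ref{LM:noncon}, which says that the difference of two arrival times cannot concentrate near the axis of a cylinder. It needs only $C^{1,1}$ bounds, and it holds whatever the singularities near the axis are. With it differences, translation derivatives and solutions of the linearized equation all obey one decay estimate in the sup norm. Genericity then follows from the area formula for a Lipschitz map, with no induction over the types of singularities.

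Several ideas come from earlier work. Removing degenerate singularities by exciting linear modes, which are reached through backward uniqueness for the adjoint equation, goes back to Herrero and Vel\'azquez \cite{HV}. For MCF this was developed in \cite{SX,Sz1,Sz2,DHS}, and \cite{Sz2} contains a local almost-everywhere statement proved by a covering argument. Theorem \ref{THM:back} is the Riemannian counterpart of \cite[Theorem 2]{DHS}. Its two geometric inputs, a sharp bound on the change of the metric and almost conicality away from the tip, have Euclidean counterparts there. The three scale argument is in the style of Simon \cite{Si}, and doubling of variables is standard for viscosity solutions. The analysis of the matrix equation $\bB'=-\bB^2$ follows Filippas and Liu \cite{FL} and Gang \cite{G}.

The main theorem is stated in Section \ref{sec:main}. Section \ref{sec:est} collects the estimates we need, and Section \ref{sec:proof} derives the theorem from them. They are proved in Sections \ref{sec:lemmas}--\ref{sec:back}.

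We write $D$ for the ambient covariant derivative and $\partial$ for coordinate derivatives. The operators $\nabla$, $\Delta$ and the second fundamental form $A$ are those of $M_t$, and $\partial_t$ is the derivative along $-H\nu$. Also $\langle x\rangle=(1+|x|^2)^{1/2}$.

\section{Main Theorem}\label{sec:main}

We use the following facts from \cite{W1,W2,W3,HH}.
\begin{itemize}
\item[(F1)] The function $u:K\to[0,\infty]$ is continuous, and locally Lipschitz where finite. The flow $K_t=\{u\geq t\}$ is smooth for a short time and obeys the comparison principle.
\item[(F2)] The singular set $S\subset\{u<\infty\}$ is relatively closed and has measure zero. Outside $S$ the flow is smooth, $H>0$ and $Du=-\nu/H$.
\item[(F3)] All singularities have convex type. That is, every tangent flow at $p\in S$ is a multiplicity one shrinking $\R^k\times\mathbb S^m$, with $k+m=n$ and $m\geq1$. If regular points $x_i$ converge to $p$, then $H(x_i)\to\infty$, and the level sets through $x_i$, dilated about $x_i$ by $H(x_i)$, subconverge smoothly to a convex hypersurface.
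\end{itemize}

Up to sign the components of $D^2u$ are $A/H$, $\nabla H/H^2$ and $\partial_tH/H^3$. They are locally bounded by (F3). Hence $u$ is locally $C^{1,1}$ and $S$ is its critical set, as in the Euclidean case \cite{CM2}. Interior estimates on balls of radius $c/H$ give $|\nabla^jA|\leq C_jH^{j+1}$.

For an orthogonal splitting $x=(y,z)\in\R^k\times\R^{m+1}$ we call
\begin{align}
U(x)=-\frac{|z|^2}{2m}
\end{align}
a \emph{cylinder function}, with axis $\{z=0\}$. By (F3), in normal coordinates at $p\in S$ every blowup limit of $r^{-2}(u(rx)-u(p))$ is a cylinder function.

The point $p$ is \emph{spherical} if $k=0$. It is a \emph{nondegenerate cylindrical singularity} if $k\geq1$ and, for some splitting,
\begin{align}\label{eq:nf}
u(x)-u(p)=U+\frac1\tau\Big(\frac{|y|^2}{2}+kU\Big)+o\Big(\frac{|x|^2}{\tau}\Big),\qquad \tau:=2\log\frac1{|x|}.
\end{align}
This is the nondegenerate normal form of \cite{SX}, written for the arrival time. We say that the flow is \emph{Morse} if $S\cap\{u\leq T\}$ is finite for every $T<\infty$, and every point of $S$ is spherical or nondegenerate.

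Let $\Sigma=\partial K$. Let $\mathcal O\subset C^\infty(\Sigma)$ be the open set of functions $a$ whose normal graphs lie in a fixed tubular neighborhood of $\Sigma$ and have positive mean curvature. We write $u_a$ for the corresponding arrival time.

\begin{theorem}\label{THM:main}
Let $N$ be any smooth Riemannian manifold of dimension $n+1\geq3$, and let $K$ and $\mathcal O$ be as above.
\begin{itemize}
\item[(1)] The set of $a\in\mathcal O$ whose flow is Morse is residual. In particular it is dense in the $C^\infty$ topology.
\item[(2)] Let $\phi_1,\phi_2,\ldots\in C^\infty(\Sigma)$ span a dense subspace of $C^0(\Sigma)$. Let $X_i$ be independent real random variables with densities, such that $a=\sum X_i\phi_i$ converges almost surely in $C^\infty$. Then almost surely on the event $\{a\in\mathcal O\}$ the flow is Morse.
\end{itemize}
\end{theorem}

We add two comments.
\begin{itemize}
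\item[(A)] If the flow becomes extinct, a Morse flow has finitely many singular points altogether. The same holds if $n\leq6$, since then the flow is smooth for large time \cite{W1}.
\item[(B)] We do not claim that the Morse condition is open. Unlike \cite{DHS}, we treat only mean convex flows.
\end{itemize}

\section{The Main Estimates}\label{sec:est}

On the regular set the linearization of \eqref{eq:arr} is the parabolic operator
\begin{align}
\cL f=\Delta f+2\langle\nabla\log H,\nabla f\rangle-\partial_tf .
\end{align}
Indeed $H\cL f=(\Delta+|A|^2+\Ric(\nu,\nu)-\partial_t)(Hf)$. In particular
\begin{align}\label{eq:Lu}
\cL u=-1,\qquad \cL|Du|=\frac{|A|^2+\Ric(\nu,\nu)}{H}.
\end{align}
For continuous $w$, inequalities $\cL w\geq -C$ are meant in the sense of smooth lower support functions.

\begin{lemma}\label{LM:max}
Let $\Omega$ be open. Suppose that for every $t<T$ the set $\overline\Omega\cap\{u\leq t\}$ is compact and contains finitely many singular points. Let $w$ be bounded, with $\cL w\geq0$, on the regular part of $\Omega\cap\{u<T\}$. If $\limsup w\leq0$ at $\partial\Omega\cap\{u<T\}$, then $w\leq0$.
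\end{lemma}

A \emph{local solution} is a pair $(g,u)$ on a ball about $0\in\R^{n+1}$, obtained by writing a metric and an arrival time in a chart, rescaling, and subtracting a constant so that $u(0)=0$. Cylinder functions with the flat metric $\delta$ are also allowed. We always assume $|\partial^2u|\leq\Lambda$, and constants may depend on $n$ and $\Lambda$. Put
\[
g_r(x)=g(rx),\qquad u_r(x)=r^{-2}u(rx).
\]
The solution is \emph{$\epsilon$-cylindrical at scale $r$} if $\|g_r-\delta\|_{C^{20}(B_1)}+\sup_{B_1}|u_r-U|\leq\epsilon$ for some cylinder function $U$.

A \emph{variation} of $u$ with error $E$ is a function $w$ of one of three kinds:
\begin{itemize}
\item[(a)] $w=u'-u$, where $(g',u')$ is another local solution, and $E=\|g'-g\|_{C^{20}}$;
\item[(b)] $w=\partial_\xi u$ for a vector $\xi$, and $E=\|\partial_\xi g\|_{C^{20}}$;
\item[(c)] $w$ is a bounded solution of $\cL w=0$ on the regular part of $\{u<0\}$, singular points do not accumulate in $\{u<0\}$, and $E=0$.
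\end{itemize}
Suprema and oscillations are taken over the domain of $w$.

\begin{lemma}\label{LM:comp}
Let $(g_j,u_j)$, and in case (a) also $(g_j',u_j')$, converge to $(\delta,U)$ in $C^{20}\times C^0$ on $B_1$. Let $w_j$ be variations with $|w_j-c_j|\leq\epsilon_j$ for constants $c_j$, and with $E_j=o(\epsilon_j)$. In case (a) assume also $\epsilon_j\to0$.

Then a subsequence of $W_j=(w_j-c_j)/\epsilon_j$ converges uniformly on smaller balls, and in $C^4$ away from the axis, to a continuous function $f$. On $B_{1/2}$,
\begin{align}\label{eq:exp}
f=h(y,U)+z\cdot\mathbf h(y,U)+O(|z|^{2+2/m}),
\end{align}
where $h(y,t)$ and $\mathbf h(y,t)$ solve the heat equation and are smooth up to $t=0$. In particular $f$ differs from an affine function by at most $C|x|^2$. The constants in these two estimates depend only on $n$.
\end{lemma}

For a variation $w$ put $\omega(r)=r^{-3/2}\osc_{B_r}w$.

\begin{lemma}\label{LM:three}
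For every sufficiently small $\theta=\theta(n)$ there is $\epsilon_0=\epsilon_0(n,\Lambda)>0$ with the following property. Suppose that $u$, and in case (a) also $u'$, is $\epsilon_0$-cylindrical at a scale $r\leq1$. Then
\begin{align}\label{eq:three}
\omega(\theta r)\geq\max\{\omega(r),E/\epsilon_0\}\quad\Longrightarrow\quad\omega(\theta^2r)\geq2\,\omega(\theta r).
\end{align}
Consequently, if the solutions are $\epsilon_0$-cylindrical at all scales $r\leq r_1\leq1$, then
\begin{align}\label{eq:dich}
\text{either}\quad\sup_{r\leq r_1}\omega(r)\leq C(\omega(r_1)+E)\quad\text{or}\quad\lim_{r\to0}\omega(r)=\infty .
\end{align}
\end{lemma}

We call $p\in S$ \emph{transversal} if there is no $\xi\neq0$ with $\partial_\xi u=O(|x-p|^{3/2})$. This does not depend on the chart, because $|Du|\leq C|x-p|$. On the regular set let $\kappa$ be the largest eigenvalue of $-A/H$.

\begin{proposition}\label{PR:nf}
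A transversal point $p$ is isolated in $S$. If it is not spherical, then \eqref{eq:nf} holds, and as $x\to0$
\begin{align}\label{eq:grad}
\partial_yu=\frac y\tau+o\Big(\frac{|x|}\tau\Big),\qquad
\partial_zu=-\frac zm+o\Big(\frac{|x|}{\sqrt\tau}\Big),\qquad
\kappa\leq\frac{1+o(1)}\tau .
\end{align}
\end{proposition}

Below $\|\cdot\|$ is the norm of $C^0(\Sigma)$. For $a,a'$ near a given $a_0\in\mathcal O$, each of the two initial domains flows inside the other within time $C\|a'-a\|$. By comparison,
\begin{align}\label{eq:lip}
|u_{a'}-u_a|\leq C\|a'-a\| .
\end{align}

\begin{proposition}\label{PR:lin}
Let $u=u_{a_0}$ and $T<\infty$. Suppose that all singular points in $\{u<T\}$ are transversal. For $\phi\in C^\infty(\Sigma)$ there is a unique bounded solution $f_\phi$ of $\cL f=0$ on the regular part of $\{u<T\}$ whose initial value is $H^{-1}$ times the normal velocity of the variation $a_0+s\phi$. Moreover:
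\begin{itemize}
\item[(1)] Suppose that $a_i,a_i'\to a_0$ and $(a_i'-a_i)/\epsilon_i\to\phi$ in $C^\infty$, and that $u_{a_i},u_{a_i'}$ are uniformly $C^{1,1}$ up to time $T$. Then $(u_{a_i'}-u_{a_i})/\epsilon_i\to f_\phi$ locally uniformly on the regular part of $\{0<u<T\}$.
\item[(2)] Let $p\in S$ with $u(p)=T$, and let $\mathcal V\subset C^\infty(\Sigma)$ be a subspace dense in $C^0(\Sigma)$. There is a subspace $V\subset\mathcal V$ of dimension $n+1$ such that
\[
\lim_{r\to0}\ \inf_{\phi\in V,\ \|\phi\|=1}\ r^{-3/2}\osc_{B_r(p)}f_\phi=\infty .
\]
\end{itemize}
\end{proposition}

Part (2) rests on backward uniqueness for the conjugate equation
\begin{align}\label{eq:conj}
\partial_t\psi+\Delta\psi+\big(|A|^2+\Ric(\nu,\nu)-H^2\big)\psi=0 .
\end{align}

\begin{theorem}\label{THM:back}
Suppose that all singular points at time $t_0$ are transversal, and that the flow is smooth on $(t_0,t_1]$. Let $\psi$ solve \eqref{eq:conj} on $(t_0,t_1]$, with $\int_{M_t}|\psi|H$ bounded. Suppose that $\int_{M_t}h\psi H\to0$ as $t\downarrow t_0$ for every smooth $h$ compactly supported in the regular set. Then $\psi\equiv0$.
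\end{theorem}

\section{Proof of the Main Theorem \ref{THM:main}}\label{sec:proof}

By Proposition \ref{PR:nf} the flow is Morse if all its singular points are transversal. Fix a subspace $\mathcal V\subset C^\infty(\Sigma)$ dense in $C^0(\Sigma)$. We prove the following claim.

\medskip
\emph{The set of $a$ for which $u_a$ has a non-transversal singular point is covered by countably many closed sets $\mathcal Z\subset\mathcal O$. For each of them there is a finite dimensional $V\subset\mathcal V$ such that $\mathcal Z\cap(\bar a+V)$ has Lebesgue measure zero for every $\bar a$.}
\medskip

Such a set $\mathcal Z$ has empty interior, which gives (1). For (2) take $\mathcal V=\mathrm{span}\{\phi_i\}$. Then $V\subset\mathrm{span}\{\phi_1,\ldots,\phi_J\}$ for some $J$. Conditioning on the $X_i$ with $i>J$ and using Fubini's theorem, we find that $\mathcal Z$ has probability zero.

\subsection{A countable decomposition}

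Fix positive integers $T_0,\Lambda$ and a small rational $r_0>0$. Let $\epsilon_0=\epsilon_0(n,2\Lambda)$. Let $\mathcal X$ be the set of pairs $(a,p)$ such that:
\begin{itemize}
\item $T_0^{-1}\leq u_a(p)\leq T_0$, and $|Du_a|+|D^2u_a|\leq\Lambda$ a.e.\ on $\{0<u_a<T_0+1\}$;
\item in normal coordinates at $p$, for every $r\leq r_0$, the function $r^{-2}(u_a(rx)-u_a(p))$ is within $\epsilon_0/4$ of a cylinder function on $B_2$.
\end{itemize}
By \eqref{eq:lip} the set $\mathcal X$ is closed in $\mathcal O\times N$. If $(a,p)\in\mathcal X$, then $p$ is singular for $u_a$. Conversely, every singular point of every $u_a$ gives a pair in one of these countably many sets. Let $\mathcal D\subset\mathcal X$ consist of the pairs with $p$ not transversal.

Transversal points are isolated, so the non-transversal points of a flow form a closed set. If this set is nonempty, then $u_a$ attains its minimum on it. We call such a minimizing pair $(a,p)$ \emph{earliest}.

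Since $\mathcal O\times N$ is second countable, it suffices to treat a neighborhood of one earliest pair $(a_0,p_0)\in\mathcal D$. We will find a closed product neighborhood $\mathcal W$, compact in the second factor, such that the projection $\mathcal Z$ of $\mathcal W\cap\mathcal D$ to $\mathcal O$ has the stated properties.

\subsection{Two upper bounds}

Use normal coordinates at $p_0$. For $r_1$ and $\mathcal W$ small and $(a,p)\in\mathcal W\cap\mathcal X$, the local solution $u_a(p+\cdot)-u_a(p)$, with metric $g(p+\cdot)$, is $\epsilon_0/2$-cylindrical at all scales $r\leq r_1$.

If $p$ is not transversal, then \eqref{eq:dich} gives a unit vector $\xi$ with $|\partial_\xi u_a|\leq C|x-p|^{3/2}$ on $B_{r_1}(p)$, where $C$ is uniform. This bound passes to limits. Hence $\mathcal W\cap\mathcal D$ and $\mathcal Z$ are closed.

Take two pairs $(a,p),(a',p')$ in $\mathcal W\cap\mathcal X$. The difference of the two local solutions is $O(|x|^2)$, and its error is at most $C|p'-p|$. So \eqref{eq:dich} and \eqref{eq:lip} give
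\begin{align}\label{eq:up1}
\osc_{B_r}\big(u_{a'}(p'+\cdot)-u_a(p+\cdot)\big)\leq C_0r^{3/2}\big(\|a'-a\|+|p'-p|\big),\qquad r\leq r_1 .
\end{align}

Now let $(a,p)\in\mathcal W\cap\mathcal D$, with $\xi$ as above. Suppose that $(a_i,p_i)\in\mathcal W\cap\mathcal X$ converge to $(a,p)$, that $(p_i-p)/\epsilon_i\to\xi$, and that $\|a_i-a\|/\epsilon_i\to\alpha<\infty$. We claim that, after increasing $C_0$ by a uniform amount,
\begin{align}\label{eq:up2}
\limsup_{i\to\infty}\ \epsilon_i^{-1}\osc_{B_r(p)}(u_{a_i}-u_a)\leq C_0\,\alpha\, r^{3/2},\qquad r=\theta^jr_1 .
\end{align}

To see this, pass to a subsequence along which $\epsilon_i^{-1}r^{-3/2}\osc_{B_r(p)}(u_{a_i}-u_a)$ has a limit $\omega_j$ for each $r=\theta^jr_1$. Since $u_{a_i}\to u_a$ in $C^1$,
\[
\epsilon_i^{-1}\big(u_{a_i}(p_i+\cdot)-u_{a_i}(p+\cdot)\big)\to\partial_\xi u_a(p+\cdot)\quad\text{uniformly}.
\]
Together with \eqref{eq:up1} and the bound on $\partial_\xi u_a$, this shows that the sequence $\omega_j$ is bounded.

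At any finite set of these scales, $u_{a_i}(p+\cdot)-u_{a_i}(p)$ is $\epsilon_0$-cylindrical for large $i$. So \eqref{eq:three} applies with $E=0$. If $\omega_{j+1}>\omega_j$ for some $j$, it gives $\omega_{j+1+l}\geq2^l\omega_{j+1}$ for all $l$, which is impossible. Thus $\omega_j\leq\omega_0$, and $\omega_0\leq C\alpha$ by \eqref{eq:lip}. This proves \eqref{eq:up2}.

\subsection{A lower bound, and the conclusion}

Since $(a_0,p_0)$ is earliest, Proposition \ref{PR:lin} applies with $T=u_{a_0}(p_0)$. Let $V$ be given by its part (2). Choose $r_*=\theta^jr_1$ such that
\[
\osc_{B_{r_*}(p_0)}f_\phi\geq3C_0r_*^{3/2}\|\phi\|\quad\text{for all }\phi\in V .
\]
By part (1) and the compactness of the unit sphere of $V$, we can shrink $\mathcal W$ so that
\begin{align}\label{eq:low}
\osc_{B_{r_*}(p)}(u_{a'}-u_a)\geq2C_0r_*^{3/2}\|a'-a\|
\end{align}
whenever $(a,p),(a',p')\in\mathcal W\cap\mathcal X$ and $a'-a\in V$.

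For such pairs \eqref{eq:up1}, \eqref{eq:low} and $|Du_{a'}|\leq\Lambda$ imply $\|a'-a\|\leq C|p'-p|$. Fix $\bar a$. The pairs in $\mathcal W\cap\mathcal X$ with $a\in\bar a+V$ therefore form the graph $a=\Psi(p)$ of a Lipschitz map, defined on a compact set $\Pi\subset\R^{n+1}$. Extend $\Psi$ to a Lipschitz map $\R^{n+1}\to\bar a+V$.

Let $p$ be a density point of $\Pi$ at which $\Psi$ is differentiable, and suppose $(\Psi(p),p)\in\mathcal D$. There are $p_i\in\Pi$ and $\epsilon_i\to0$ with $(p_i-p)/\epsilon_i\to\xi$. Then \eqref{eq:up2} holds with $\alpha=\|\partial_\xi\Psi(p)\|$. Comparing with \eqref{eq:low} gives $2\alpha\leq\alpha$, so $\partial_\xi\Psi(p)=0$.

Thus the Jacobian of $\Psi$ vanishes at almost every $p$ with $(\Psi(p),p)\in\mathcal W\cap\mathcal D$. Since $\dim V=n+1$, the area formula shows that $\mathcal Z\cap(\bar a+V)$ has measure zero. \qed

\section{Proof of Lemmas \ref{LM:max}, \ref{LM:comp} and \ref{LM:three}}\label{sec:lemmas}

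\subsection{Non-concentration at the axis}

\begin{lemma}\label{LM:noncon}
In the setting of Lemma \ref{LM:comp}, let $\bar x$ lie on the axis, with $B_{2s}(\bar x)\subset B_1$, and let $x_j\to\bar x$. Then for $0<d<s$
\begin{align}\label{eq:noncon}
\limsup_j W_j(x_j)\leq\limsup_j\ \sup_{B_s(\bar x)\cap\{|z|=d\}}W_j+Cd/s .
\end{align}
The same holds for any functions with $|W_j|\leq1$ and $\cL W_j\geq-1$ on the regular part of $\{u_j<t_j\}$, where $t_j\in[0,\infty]$, provided that singular points do not accumulate in $\{u_j<t_j\}$.
\end{lemma}

\begin{proof}
Let $\Omega=B_s(\bar x)\cap\{|z|<d\}$. For large $j$ we have $|u_j|\leq Cd^2$ and $|\partial u_j|\leq Cd$ on $\overline\Omega$.

\emph{Case (a).} Drop the index $j$, and absorb $c_j$ into $u'$. Put
\[
\zeta=2\epsilon|x-\bar x|^2/s^2,\qquad\rho=C_1\epsilon/s,\qquad\sigma=C_2\epsilon/s^2,
\]
where $C_1\ll C_2$ are large constants. Maximize
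\[
u'(x')-\zeta(x')-(1+\sigma)u(x)\qquad\text{over } x'\in\overline\Omega,\ |x-x'|\leq\rho .
\]
We claim that $x'\in\partial\Omega$ at a maximum. Suppose instead that $x'\in\Omega$.

The point $x$ minimizes $u$ on $\overline B_\rho(x')$. It is not critical, because no cylinder function is nonnegative on a half space. Hence $x'=x+\rho e$, where $q=|\partial u(x)|$ and $e=\partial u(x)/q$. Moreover the form $\mathsf A=-q^{-1}\partial^2u(x)|_{e^\perp}$ satisfies $\mathsf A\leq1/\rho$.

In coordinates \eqref{eq:arr} reads
\[
\mathsf a^{il}(x,\partial u)\big(\partial_{il}u-\Gamma^h_{il}\partial_hu\big)=-1,
\]
where contraction with $\mathsf a$ is the $g$-trace over $e^\perp$. The Christoffel symbols are small, so $q\tr_g\mathsf A\geq1/2$. With $\mathsf A_+$ the positive part of $\mathsf A$, it follows that
\begin{align}\label{eq:gain}
q\geq c\rho,\qquad q\tr_g\mathsf A_+^2\geq c/q .
\end{align}

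Translating $x$ and $x'$ together gives $\partial u'(x')=(1+\sigma)\partial u(x)+\partial\zeta(x')$. This is nonzero if $C_1$ is large, so $x'$ is a regular point of $u'$. For $\eta\perp e$ consider the admissible pairs
\[
x'(h)=x'+h\eta,\qquad x(h)=x'(h)-\rho\,\frac{e-h\mathsf A_+\eta}{|e-h\mathsf A_+\eta|}.
\]
At $h=0$ the curve $x(h)$ has velocity $(1+\rho\mathsf A_+)\eta$ and acceleration $\rho|\mathsf A_+\eta|^2e$. The second derivative test gives
\[
\partial^2(u'-\zeta)(x')(\eta,\eta)\leq(1+\sigma)\big[\partial^2u(x)(\eta,\eta)-q\rho|\mathsf A_+\eta|^2\big].
\]

Take the $g$-trace, and use \eqref{eq:gain} and the equations for $u$ and $u'$. The coefficient matrices $\mathsf a$ of the two equations differ by at most $C(|\partial\zeta|/q+\rho+E)$, and $|\partial^2u'|\leq\Lambda$. We obtain
\[
\sigma+\frac{c\rho}q\leq C\Big(|\partial^2\zeta|+\frac{|\partial\zeta|}q+\rho+E\Big).
\]
This is false if first $C_1$ and then $C_2$ are chosen large. The claim follows.

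The maximum is at least its value at $x=x'=x_j$, which is $w(x_j)-o(\epsilon)$. Since $u(x)\geq u(x')-\rho|\partial u(x')|-\Lambda\rho^2$, it is at most $\sup_{\partial\Omega}(w-\zeta)+C\epsilon d/s$. On $\partial B_s(\bar x)$ we have $w-\zeta\leq-\epsilon\leq\inf w$. This proves \eqref{eq:noncon}.

\emph{Case (b).} Apply case (a) with $u_j'=u_j(\cdot+h_j\xi_j)$, where $h_j\to0$ so fast that the difference quotient is uniformly within $o(\epsilon_j)$ of $w_j$.

\emph{Subsolutions, including case (c).} Put
\[
\beta=2|x-\bar x|^2/s^2+C_2s^{-2}u-C_1s^{-1}|Du| .
\]
By \eqref{eq:Lu}, $|A|^2\geq H^2/n$ and $|\nabla\log H|\leq CH$,
\[
\cL\beta\leq Cs^{-2}+CHs^{-1}-C_2s^{-2}-C_1s^{-1}(H/n-C)\leq-1 .
\]
Apply Lemma \ref{LM:max} on $\Omega$ to $W_j-\beta$ minus its boundary supremum. This gives \eqref{eq:noncon} as before.

If $\overline\Omega$ contains no singular point, this step uses only the classical maximum principle. Only that special case is used in the proof of Lemma \ref{LM:max}.
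\end{proof}

\subsection{Proof of Lemma \ref{LM:max}}

Replace $w$ by $w_+$, and argue by induction over the singular times. Suppose that $w=0$ on $\{u<t_0\}$, and let $p\in\Omega$ be singular with $u(p)=t_0<T$. We claim that $w(x_j)\to0$ for all regular $x_j\to p$.

Rescale about $p$ so that $|x_j|=1/2$. Along a subsequence $x_j\to\bar x$, and the rescaled solutions converge to some $U$. If $\bar x$ is off the axis, then $u(x_j)<t_0$ for large $j$. If $\bar x$ is on the axis, apply Lemma \ref{LM:noncon} with $s=1/8$. The ball $B_{2s}(\bar x)$ contains no singular point of the domain of $w$, and $w$ vanishes on its intersection with $\{|z|=d\}$. So $\limsup w(x_j)\leq Cd$ for every small $d$, and the claim follows.

Now let $t$ be less than $T$ and less than the next singular time. If $w$ were positive somewhere in $\{u\leq t\}$, then $w-\epsilon(u-t_0)$ would attain its maximum over $\{t_0\leq u\leq t\}$, for small $\epsilon$, at a regular point of $\Omega$ with $u>t_0$. This contradicts $\cL(w-\epsilon u)\geq\epsilon$. The same classical argument starts the induction. \qed

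\subsection{Proof of Lemma \ref{LM:comp}}

Away from the axis the $u_j$ have gradient bounded below and bounded Hessian, so their higher derivatives converge. There $W_j$ solves a linear parabolic equation along the level sets of $u_j$, with a source tending to zero. Hence a subsequence converges off the axis to a bounded solution of
\begin{align}\label{eq:limit}
\partial_tf=\Delta_yf+\frac1{2m|t|}\Delta_{\mathbb S^m}f,\qquad t=U<0 .
\end{align}

Decompose $f$ in spherical harmonics. The part of degree zero, $h$, is caloric in $(y,t)$. The part of degree one is $z\cdot\mathbf h$, with $\mathbf h$ caloric. If $F(y,t)$ is the $L^2(\mathbb S^m)$ norm of the remaining part, then $|t|^{-1-1/m}F$ is subcaloric.

These three functions are $O(|t|^{-2})$. We claim that they are locally bounded up to $t=0$. To estimate one of them at $(y_0,t_0)$, multiply by a cutoff and integrate against the backward heat kernel. Where the spatial cutoff varies, the kernel and its gradient are $O((t_0-t)^2)$, and $t_0-t\leq|t|$. This proves the claim.

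Interior estimates at scale $|z|$ now give \eqref{eq:exp}, near every point of the axis. So $f$ extends continuously to the axis. Apply \eqref{eq:noncon} to $\pm W_j$, and let first $d\to0$ and then $s\to0$. We find $W_j(x_j)\to f(\bar x)$ whenever $x_j\to\bar x$. Hence the convergence is locally uniform. \qed

\subsection{Proof of Lemma \ref{LM:three}}

Suppose that \eqref{eq:three} fails along a sequence with $\epsilon_0\to0$. Rescale to $r=1$, and put $\epsilon_j=\osc_{B_1}w_j>0$. The hypothesis gives $E_j=o(\epsilon_j)$.

In case (a) the limits $U$ and $U'$ of the two solutions coincide. Otherwise $\omega(\theta)/\omega(1)\to\theta^{1/2}<1$, because $U'-U$ is homogeneous of degree two.

So Lemma \ref{LM:comp} applies. The limit $f$ satisfies $\osc_{B_\theta}f\geq\theta^{3/2}$, and differs from an affine function by at most $C|x|^2$. For small $\theta$ this gives
\[
\osc_{B_{\theta^2}}f\geq\tfrac14\theta\,\osc_{B_\theta}f>2\theta^{3/2}\osc_{B_\theta}f,
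\]
a contradiction.

For \eqref{eq:dich}, consider the first $j$, if there is one, with $\omega(\theta^jr_1)>\max\{\omega(r_1),E/\epsilon_0\}$. From there on \eqref{eq:three} can be iterated. \qed

\section{Proof of Proposition \ref{PR:nf}}

Use normal coordinates at $p$, with $u(p)=0$.

\subsection{The gradient is almost linear}

For every unit vector $\xi$, the second alternative of \eqref{eq:dich} holds for $w=\partial_\xi u$. So the hypothesis of \eqref{eq:three} holds strictly at some scale $\theta^jr_1$, and then at all later ones. The strict hypothesis is an open condition on $\xi$. By compactness, after decreasing $r_1$, uniformly in $\xi$,
\begin{align}\label{eq:doub}
\omega(r)\geq c,\qquad\omega(Lr)\leq C\omega(r)\qquad\text{for }1\leq L\leq r_1/r .
\end{align}

Apply Lemma \ref{LM:comp} on larger and larger balls. As $r\to0$, the functions $\partial_\xi u_r$, divided by their oscillation on $B_1$, subconverge to nonzero entire solutions of \eqref{eq:limit} which vanish at $0$ and are $O(\langle x\rangle^{3/2})$. Such a solution is linear: apply the last estimate of Lemma \ref{LM:comp} on $B_L$, and let $L\to\infty$.

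Let $Z=Z(r)$ be the average of $\partial^2u$ over $B_r$. It is symmetric, and by the divergence theorem it passes to these limits. Hence $Z$ is invertible, and
\begin{align}\label{eq:lin}
\partial_\xi u_r(x)=\langle Z\xi,x\rangle+o(|Z\xi|),
\end{align}
uniformly in $\xi$ and locally uniformly in $x$. Equivalently $\partial u_r(x)=Z(x+o(1))$. So $p$ is an isolated critical point.

From now on $p$ is not spherical. By \eqref{eq:lin}, $Z(Lr)=(1+o(1))Z(r)$ for $L$ in compact subsets of $(0,\infty)$, where $o(1)$ is a matrix. Consequently
\begin{align}\label{eq:slow}
|Z(r)\xi|\geq r^{o(1)}|\xi| .
\end{align}
The matrix $Z$ has $k$ eigenvalues near $0$ and $m+1$ near $-1/m$, where $k\geq1$ is independent of small $r$. Let $U^r$ be the cylinder function whose axis is spanned by the first $k$ eigenvectors. Let $\bB$ be the restriction of $Z$ to this axis, extended by zero, and let $b=b(r)=|\bB|$. For $L$ in compact sets,
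\begin{align}\label{eq:slow2}
b(Lr)=(1+o(1))b(r),\qquad\sup_{B_1}|U^{Lr}-U^r|=o(b(r)).
\end{align}

\subsection{The quadratic term}

Let $e(r)=\sup_{B_1}|u_r-U^r|$. We claim that for a small fixed $\theta_1$ and all small $r$,
\[
e(\theta_1r)\leq\tfrac12e(r)+Cb(r).
\]
Otherwise the inequality fails along a sequence $r\to0$ with $C\to\infty$, and then $b=o(e)$ by \eqref{eq:slow2}. The variations $u_r-U^r$ have error $O(r)=o(e)$, by \eqref{eq:slow}. So $(u_r-U^r)/e$ subconverges to some $f$.

By \eqref{eq:dich} we have $f=O(|x|^{3/2})$. By \eqref{eq:lin}, $f$ does not depend on $y$. Thus $h$ and $\mathbf h$ in \eqref{eq:exp} are constant, hence zero, and $|f|\leq C|x|^{2+2/m}$. This gives $e(\theta_1r)\leq(C\theta_1^{2/m}+o(1))e(r)$, a contradiction.

The claim and \eqref{eq:slow2} imply $e\leq Cb$. Iterating \eqref{eq:slow2} we get
\begin{align}\label{eq:poly}
|u_r-U^r|\leq Cb\langle x\rangle^{2+1/n}\qquad\text{for }|x|\leq r_1/r .
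\end{align}
In coordinates adapted to $U^r$ put $Q=\frac12\langle\bB y,y\rangle+(\tr\bB)U^r$. It solves \eqref{eq:limit}.

Every limit of $(u_r-U^r-Q)/b$ is independent of $y$ by \eqref{eq:lin}, is $O(|x|^{3/2})$ at the origin, and is $O(\langle x\rangle^{2+1/n})$. Since $1/n<2/m$, applying \eqref{eq:exp} on $B_L$ with $L\to\infty$ shows that it vanishes. Hence
\begin{align}\label{eq:quad}
u_r=U^r+Q+o(b),
\end{align}
locally uniformly, and in $C^4$ away from the axis.

\subsection{The equation for $\bB$}

In this subsection $r=e^{-\tau/2}$ with $\tau$ an integer, and all geometric quantities are Euclidean. Let $R=b^{-1/10}$, and let $\chi$ be a cutoff equal to $1$ on $B_R$ and supported in $B_{2R}$.

Consider $B_{3R}\cap\{-2\leq u_r\leq-1/10\}$. There \eqref{eq:poly}, \eqref{eq:doub} and interior estimates bound $u_r-U^r$ and its first four derivatives by $Cb\langle x\rangle^3$. They bound $\partial_\xi u_r$ and its first four derivatives by $C|Z\xi|\langle x\rangle^2$. This justifies dominated convergence below. The cutoff causes errors $O(b^{10})|Z\xi|$, and the metric causes errors $O(r^{1/2})|\xi|$. By \eqref{eq:slow} both are $o(b)|Z\xi|$.

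For $-1\leq t\leq-1/e$ define a matrix $J(t)$ by
\[
J(t)\xi=c_0\int_{\{u_r=t\}}v\,x\,d\gamma,\qquad v=-\langle\xi,\nu\rangle=\frac{\partial_\xi u_r}{|\partial u_r|},\qquad d\gamma=|t|^{-\frac{n+1}2}e^{-\frac{|x|^2}{4|t|}}\chi\,d\mu .
\]
By \eqref{eq:lin}, for a suitable $c_0>0$, we have $J(t)=(J_0+o(1))Z$. Here $J_0$ equals $1$ on the axis and $\frac m{m+1}$ on its orthogonal complement.

In Euclidean MCF, $\partial_tv=\Delta v+|A|^2v$. Put $\mathfrak h=H-\langle x,\nu\rangle/2|t|$. Huisken's identity \cite{Hu} for the backward heat kernel, together with $\partial_tx=\Delta x=-H\nu$, gives
\[
J'(t)\xi=c_0\int v\Big[\Big(|A|^2-\frac1{2|t|}-\mathfrak h^2\Big)x-2\mathfrak h\nu\Big]d\gamma+o(b)|Z\xi| .
\]
We have $\mathfrak h=o(b)$, because the function $U^r+Q$ in \eqref{eq:quad} is homogeneous of degree two. Also by \eqref{eq:quad},
\[
|A|^2-\frac1{2|t|}=-\frac1{4t^2}\big(\langle\bB y,y\rangle-2|t|\tr\bB\big)+o(b).
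\]
Under $d\gamma$ the $y_i$ are asymptotically independent Gaussians of variance $2|t|$. Computing their fourth moments we find
\[
J'(t)=-|t|^{-1}\bB Z+o(b)Z .
\]

Define the symmetric matrix
\[
G(\tau)=2c_0\int_{\{u_r>-1\}}\partial^2\big(\chi e^{-|x|^2/4}\big)\,dx .
\]
By the divergence theorem and scaling, $G(\tau)=J(-1)$ and $G(\tau+1)=J(-1/e)$ up to cutoff errors. Since $\bB J_0=\bB$, integrating in $t$ gives
\begin{align}\label{eq:ric}
G(\tau+1)=\big(1-\bB+o(b)\big)G(\tau).
\end{align}

Let $\lambda_1\leq\cdots\leq\lambda_k$ be the small eigenvalues of $G(\tau)$, and $P(\tau)$ their spectral projection. From $G=(J_0+o(1))Z$ we see that $GP=\bB+o(b)$, and that $P$ is within $o(b)$ of the projection to the axis of $U^r$. Thus $G(\tau+1)P=GP-(GP)^2+o(b^2)$. By symmetry and the spectral gap,
\begin{align}\label{eq:eig}
\lambda_i(\tau+1)=\lambda_i-\lambda_i^2+o(b^2),\qquad P(\tau+1)=P(\tau)+o(b^2).
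\end{align}

Suppose that $\lambda_1<0$ and $\lambda_k\leq2|\lambda_1|$ at some large $\tau$. By \eqref{eq:eig} this persists and $\lambda_1$ decreases forever, contradicting $b\to0$. So eventually $\lambda_k>2\max\{-\lambda_1,0\}$. Then $b=(1+o(1))\lambda_k$, and \eqref{eq:eig} gives $\tau\lambda_k\to1$.

The ratios $\mu_i=\lambda_i/\lambda_k\in[-\frac12,1]$ satisfy
\[
\mu_i(\tau+1)=\mu_i+\lambda_k\big(\mu_i-\mu_i^2+o(1)\big).
\]
Since $\sum_\tau\lambda_k=\infty$, each tends to $0$ or to $1$. Suppose that $l$ of them tend to $1$. Taking determinants in \eqref{eq:ric} gives $|\det G|=\tau^{-l+o(1)}$. On the other hand $|\det G|\leq Cb^k\leq C\tau^{-k}$. Hence $l=k$.

By \eqref{eq:eig}, $P(\tau)$ converges to a limit $P_\infty$ at rate $o(1/\tau)$, and $\bB=\tau^{-1}P_\infty+o(1/\tau)$. Now \eqref{eq:quad}, \eqref{eq:lin} and \eqref{eq:slow2} give \eqref{eq:nf} and the first estimate in \eqref{eq:grad}. The second follows by interpolating between \eqref{eq:nf} and the $C^{1,1}$ bound.

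\subsection{The estimate for $\kappa$}

The evolution equations for $A$ and $H$ give $\cL(A/H)=O(1)$ near $p$, so $\cL\kappa_+\geq-C$. Also $\kappa$ is the largest eigenvalue of $D^2u$ on the tangent space of the level set. So by \eqref{eq:quad}, $2\log(1/r)\,\kappa(rx)\to1$ locally uniformly off the axis.

Let $\mu(r)=\sup_{B_r}\kappa_+$. Apply Lemma \ref{LM:noncon} to $\kappa_+(rx)/\mu(r)$, with $d$ arbitrarily small. We get
\[
\mu(r/2)\leq\frac1{2\log(1/r)}+o(\mu(r)).
\]
Iterating, $\limsup_{r\to0}2\log(1/r)\mu(r)\leq1$. This is the last estimate in \eqref{eq:grad}. \qed

\section{Proof of Proposition \ref{PR:lin}}

By Proposition \ref{PR:nf} there are finitely many singular points in $\{u\leq t\}$ for each $t<T$.

\subsection{The linear equation, and part (1)}

Let $s<T$ be a regular time and $h\in C^0(M_s)$. We claim that there is a unique bounded solution of $\cL f=0$ on the regular part of $\{s<u<T\}$ with initial value $h$. Uniqueness and the bound $|f|\leq\sup|h|$ follow from Lemma \ref{LM:max}.

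For existence we must pass a singular time $t_0$. The solution for $u<t_0$ extends smoothly to the regular points of $M_{t_0}$. Extend these values to a bounded continuous function on the regular part of $\{u\geq t_0\}$. Solve the equation with this function as data on $M_{t_0+\epsilon}$, and take a subsequential limit as $\epsilon\to0$. By local barriers the limit attains the given values at the regular points of $M_{t_0}$. By local uniqueness it continues the earlier solution smoothly.

We write $\mathcal P_{t,s}h=f|_{M_t}$. In particular $f_\phi$ is well defined and linear in $\phi$.

In part (1) the quotients are bounded by \eqref{eq:lip}. On compact subsets of the regular set the arrival times converge smoothly, by the uniform $C^{1,1}$ bound. So the quotients subconverge to a bounded solution of $\cL f=0$. For a short time the flow depends smoothly on $a$, so this solution has the initial value of $f_\phi$. By uniqueness it is $f_\phi$.

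\subsection{Dense range}

Let $t<T$ be a regular time. We claim that $\{f_\phi|_{M_t}:\phi\in\mathcal V\}$ is dense in $C^0(M_t)$.

Let $\mu$ be a signed measure annihilating this space. For regular times $s<t$ define $\mu_s$ by $\int h\,d\mu_s=\int\mathcal P_{t,s}h\,d\mu$. Then $\|\mu_s\|\leq\|\mu\|$, and $\mu_0=0$. On each open interval of regular times $\mu_s$ has a smooth density $\psi H$, where $\psi$ solves \eqref{eq:conj}.

On such an interval, classical backward uniqueness \cite{AN} shows that $\mu_s$ vanishes either at all times or at none. In particular it vanishes up to the first singular time.

Suppose that $\mu_s=0$ for all regular $s<t_0$, where $t_0<t$ is singular. Let $h$ be smooth and compactly supported in the regular set. Then $|\cL h|\leq C$. So Lemma \ref{LM:max} gives $|\mathcal P_{s,s'}h-h|\leq C(s-s')$ for regular $s'<t_0<s$. Hence $\int h\,d\mu_s\to0$ as $s\downarrow t_0$. By Theorem \ref{THM:back}, $\mu_s$ vanishes on the next interval too.

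After finitely many steps we get $\mu_s=0$ for $s$ near $t$, and so $\mu=0$.

\subsection{Part (2)}

Use normal coordinates at $p$. Choose $r_j\to0$ such that the times $T-r_j^2$ are regular and the rescalings $u_{r_j}$ converge to some $U$. The $n+1$ functions
\[
e^{-U}\sin y_1,\ \ldots,\ e^{-U}\sin y_k,\quad z_1,\ \ldots,\ z_{m+1}
\]
are bounded solutions of \eqref{eq:limit} on $\{-1\leq U<0\}$. Denote them by $h_i$. Their linear parts at $0$ are the coordinate functions.

Restrict $h_i$ to the rescaled slice $\{u_{r_j}=-1\}$, and cut it off at a radius tending slowly to infinity. By the previous subsection there is $\phi_{ij}\in\mathcal V$ such that $f_{\phi_{ij}}$ is within $1/j$ of this function on the whole of $M_{T-r_j^2}$.

By Lemma \ref{LM:max} the functions $f_{\phi_{ij}}$ are uniformly bounded from that time on. After rescaling they converge to $h_i$, because bounded solutions of \eqref{eq:limit} are determined by their initial values. By Lemma \ref{LM:comp}, case (c), the convergence is uniform on $B_{1/2}$.

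Recall that $\theta$ is small. So for one large $j$, every nontrivial combination $\phi$ of $\phi_{1j},\ldots,\phi_{n+1,j}$ satisfies $\omega(\theta r_j/2)>\omega(r_j/2)$ for $w=f_\phi$. In particular these functions are linearly independent. Let $V$ be their span. Iterating \eqref{eq:three} proves (2). \qed

\section{Proof of Theorem \ref{THM:back}}\label{sec:back}

Normalize $t_0=0$. Extended by zero to $t\leq0$, $\psi$ is a distributional solution on the regular set near $t=0$, hence smooth there. The integral bound and interior estimates give $|\psi|+|\nabla\psi|\leq CH^{n}$.

There are finitely many singular points at time $0$. Near the spherical ones $M_t$ is empty for $t>0$. We first record the geometry in a small ball $B_{r_0}(p)$ about one of the others. Write $\rho=|x|$ and $\tau=2\log(1/\rho)$.

On $\{u=t\geq0\}$, \eqref{eq:nf} and \eqref{eq:grad} give, as $\rho\to0$,
\begin{align}\label{eq:geo}
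|z|\leq\frac{C\rho}{\sqrt\tau},\quad t\leq\frac{(1+o(1))\rho^2}{2\tau},\quad\partial_{|y|}u=\frac{(1+o(1))\rho}\tau,\quad x\cdot\partial u=2t+o\Big(\frac{\rho^2}\tau\Big).
\end{align}
So $tH^2\leq(\frac12+o(1))\tau$. Combining this with the bound on $\kappa$, we have on all of $M_t$, for small $t>0$,
\begin{align}\label{eq:strain}
H^2\leq\frac{C\log(1/t)}t,\qquad HA\geq-\frac{0.51}t\,g .
\end{align}

Now restrict to the region $t\leq\rho^2/(L\tau)$, with $L$ large. There $|z|\geq c\rho/\sqrt\tau$, so $H^2\leq C\tau/\rho^2$. We have $\nabla^2\rho^2=2g+O(\rho^2)+O(H^2|x\cdot\partial u|)$, and the last term is $O(1/L)+o(1)$ by \eqref{eq:geo}. So for $L$ large and $r_0$ small, in this region,
\begin{align}\label{eq:cone}
\frac c\rho\leq H\leq\frac{C\sqrt\tau}\rho,\qquad|\nabla\rho|\geq\frac12,\qquad\nabla^2\rho^{3/2}\geq\frac12\rho^{-1/2}g .
\end{align}

\subsection{A lower bound}

We use the method of Agmon and Nirenberg \cite{AN}. Suppose that $\psi\not\equiv0$. Put $I=\int\psi^2$, $\mathcal N=I^{-1}\int|\nabla\psi|^2$ and $Y=\Delta\psi+\mathcal N\psi$. Let $\mathsf q$ be the potential in \eqref{eq:conj}.

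Using $\partial_tg=-2HA$, $\partial_td\mu=-H^2d\mu$ and $\int\psi Y=0$, we compute
\[
-I\,\mathcal N'=-2\int Y^2-\int(2\mathsf q+H^2)\psi Y-2\int HA(\nabla\psi,\nabla\psi)+\frac12\int\psi^2\Delta H^2 .
\]
Here $|\mathsf q|\leq CH^2$ and $|\Delta H^2|\leq CH^4$. So \eqref{eq:strain} gives
\[
-\mathcal N'\leq\frac{1.02}t\,\mathcal N+\frac{C\log^2(1/t)}{t^2}.
\]
Hence $\mathcal N\leq Ct^{-1.02}$. Since $(\log I)'\leq2\mathcal N+C\sup H^2$, we conclude that for small $t$
\begin{align}\label{eq:lower}
\|\psi(t)\|_{L^2(M_t)}\geq\exp\big(-Ct^{-1/50}\big).
\end{align}
We will contradict this in three steps, moving toward the singular points.

\subsection{A Carleman inequality, and the regular region}

Let $\eta$ be compactly supported in the regular set and vanish at both ends of a time interval. Let $\Phi$ be smooth and $f=e^\Phi\eta$. Then
\[
e^\Phi\big(\partial_t+\Delta-\tfrac12H^2\big)\eta=\mathsf Sf+\big(X+\tfrac12\mathsf d\big)f,
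\]
where
\[
\mathsf S=\Delta+|\nabla\Phi|^2-\Phi_t,\qquad X=\partial_t-2\nabla\Phi,\qquad\mathsf d=-H^2-2\Delta\Phi .
\]
With respect to $d\mu\,dt$ the operator $\mathsf S$ is symmetric and $X+\frac12\mathsf d$ is antisymmetric. Integrating the cross term by parts gives
\begin{align}\label{eq:carl}
\big\|e^\Phi\big(\partial_t+\Delta-\tfrac12H^2\big)\eta\big\|^2\geq\|\mathsf Sf\|^2+\iint\mathsf T(\nabla f,\nabla f)+\mathsf Wf^2,
\end{align}
where $\mathsf T=4\nabla^2\Phi+2HA$ and
\[
\mathsf W=\Phi_{tt}-4\langle\nabla\Phi,\nabla\Phi_t\rangle+(4\nabla^2\Phi-2HA)(\nabla\Phi,\nabla\Phi)+\tfrac12\Delta\mathsf d .
\]

Let $T>0$ be small. Fix a smooth $\varphi:N\to[0,1]$ equal to $1$ on the balls $B_{r_0/8}(p)$ about the singular points at time $0$, and equal to $0$ outside the balls $B_{r_0/4}(p)$. Take
\[
\Phi=\Theta\big(4(1-t/T)^2-5\varphi\big),\qquad\Theta=c/T .
\]
Outside the balls $B_{r_0/16}(p)$ the geometry is bounded. There $\mathsf W\geq8\Theta T^{-2}-C\Theta^3$ and $\mathsf T\geq-C\Theta g$. Moreover
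\[
\|\nabla f\|^2\leq C(\Theta^2+\Theta/T)\|f\|^2+\|f\|\,\|\mathsf Sf\| .
\]
So for $c$ small the right side of \eqref{eq:carl} is at least $\Theta T^{-2}\|f\|^2$, which absorbs the potential of \eqref{eq:conj}.

Let $\eta$ be $\psi$ times cutoffs which vary only where $t\geq3T/4$ or $\varphi=1$. There $\Phi\leq\Theta/4$, while $\Phi\geq\Theta$ where $t\leq T/2$ and $\varphi=0$. So the squared $L^2$ norm of $\psi$ on the latter set is at most $Ce^{-\Theta}$. By interior estimates, for some $c_1>0$ and small $t$,
\begin{align}\label{eq:reg}
|\psi|+|\nabla\psi|\leq e^{-c_1/t}\qquad\text{outside the balls }B_{r_0/3}(p).
\end{align}

\subsection{The almost conical region}

Fix $p$, and put $\ell=\log(1/T)$ and $\rho_0=\sqrt{LT\ell}$. Then \eqref{eq:cone} holds for $0\leq t\leq T$ and $\rho_0\leq\rho\leq r_0$, and there $\tau\leq\ell$. We take a weight of the type used in \cite{ESS}:
\[
\Phi=\alpha(t)\rho^{3/2},\qquad\alpha(t)=\frac{c_2}T\Big(1-\frac tT\Big),\qquad\Theta=\frac{c_2\rho_0^{3/2}}T\geq c\,T^{-1/4},
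\]
where $c_2r_0^{3/2}<c_1$. We work on $\{\Phi\geq\Theta\}$, where automatically $\rho\geq\rho_0$ and $t<T$.

On this set $\Phi\gg\ell^2\geq c\rho^4H^4$, and $|\partial_t^i\nabla^j\rho^{3/2}|\leq C\rho^{3/2}H^{2i+j}$. By \eqref{eq:cone} we have $\mathsf T\geq0$. The function $\mathsf W$ contains the two positive terms
\[
4\nabla^2\Phi(\nabla\Phi,\nabla\Phi)\geq c\,\Phi^3\rho^{-4},\qquad4\alpha|\alpha'|\,|\nabla\rho^{3/2}|^2\geq c\,\Phi\,|\alpha'|\rho^{-1/2}.
\]
All its other terms are bounded by $C\Phi^2H^4+C|\alpha'|\rho^{3/2}H^2$. Therefore $\mathsf W\geq c\,\Phi^3\rho^{-4}\gg H^4$, and again the potential is absorbed.

Let $\eta$ be $\psi$ times cutoffs which vary only where $\Theta\leq\Phi\leq2\Theta$ or $r_0/2\leq\rho\leq r_0$. In \eqref{eq:carl} the first cutoff contributes at most $T^{-C}e^{4\Theta}$. The second contributes at most $T^{-C}$, by \eqref{eq:reg}.

For $t\leq0.6T$ and $\rho\geq4\rho_0$ we have $\Phi\geq3\Theta$. So the squared $L^2$ norm of $\psi$ on this set, with $\rho\leq r_0/2$, is at most $T^{-C}e^{-2\Theta}$. Take $T=2t$. By interior estimates and \eqref{eq:reg},
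\begin{align}\label{eq:mid}
|\psi|\leq\exp\big(-t^{-1/5}\big)\qquad\text{on }M_t\text{ outside the balls }B_{5\rho_0}(p).
\end{align}

\subsection{The tip region}

We use the two-sphere one-cylinder inequality of Escauriaza, Fern\'andez and Vessella \cite{EFV} in the following form. Let $\psi$ solve a backward uniformly parabolic equation on $B_1\times[0,1)$, whose coefficients are bounded in $C^2$. There are constants $0<4s_1\leq s_2<1$, $\vartheta\in(0,1)$ and $C$, depending only on the ellipticity and these bounds, such that
\begin{align}\label{eq:efv}
\|\psi(0)\|_{L^2(B_{s_2})}\leq C\|\psi(0)\|_{L^2(B_{s_1})}^{\vartheta}\big(\sup|\psi|\big)^{1-\vartheta}.
\end{align}
After rescaling, this applies with uniform constants on the parabolic neighborhood of size $c/H$ of any point of $M_t$ near $p$. There $|\psi|\leq t^{-C}$.

Let $x\in M_t$ with $\rho\leq5\rho_0$. Follow the curve in $M_t$ starting at $x$ along which $y/|y|$ and $z/|z|$ are constant and $|z|$ increases. If $z=0$, choose any direction. The curve exists because $\partial_{|y|}u>0$.

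As long as $\rho\leq6\rho_0$, \eqref{eq:geo} gives $\rho\geq c\sqrt{t\ell}$, $\partial_{|y|}u\geq c\sqrt{t/\ell}$ and $|z|\leq C\sqrt t$. The last bound forces the curve to reach $\rho=6\rho_0$. Its length element is at most $C|Du|\,(\partial_{|y|}u)^{-1}d|z|$. Hence along it
\[
\int H\leq C\int\frac{d|z|}{\partial_{|y|}u}\leq C\sqrt\ell .
\]

So $x$ is joined to the region of \eqref{eq:mid} by a chain of at most $C\sqrt\ell$ balls of radius comparable to $1/H$. Iterate \eqref{eq:efv} along the chain. Since $\vartheta^{C\sqrt\ell}=t^{o(1)}$, we obtain, after interpolating with the gradient bound,
\[
|\psi(x)|\leq t^{-C}\exp\big(-t^{-1/5+o(1)}\big)\leq\exp\big(-t^{-1/6}\big).
\]
Together with \eqref{eq:mid} this bounds $\psi$ on all of $M_t$. The area of $M_t$ is bounded, so \eqref{eq:lower} fails for small $t$. Hence $\psi\equiv0$. \qed

\end{document}
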